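\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbf{R}} \def\H{\mathbf{H}} \def\E{\mathbb{E}} \def\P{\mathbb{P}}
\def\F{\mathcal{F}} \def\En{\mathcal{E}} \def\B{\mathcal{B}} \def\one{\mathbf{1}}
\def\wt{\widetilde}

\title{Existence and uniqueness of the critical L\'evy multiplicative chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the critical chaos of the log-infinitely divisible fields of Barral--Mandelbrot and Bacry--Muzy, in every dimension and for every critical L\'evy noise, with no further moment assumption. The limit is non-atomic, and truncation and convolution approximations lead to the same measure. The latter fact comes from a comparison theorem for L\'evy chaos that holds for arbitrary normalizations.
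\end{abstract}

\maketitle

\section{Introduction}

Kahane \cite{K} introduced multiplicative chaos as a stationary version of Mandelbrot's cascades. A cascade may have arbitrary weights, whereas the best developed part of Kahane's theory is log-normal. Several standard models of intermittency are of a different kind, among them the log-stable \cite{SL} and log-Poisson \cite{SW} ones. Their stationary counterparts were found by Barral and Mandelbrot \cite{BMa} and by Bacry and Muzy \cite{BMu}, and were extended in \cite{Ch,RSV}. They are known as \emph{L\'evy multiplicative chaos}.

Let us describe the model. Equip $\H:=\R^d\times[0,\infty)$ with the measure $m:=e^{sd}\,du\,ds$, which is the hyperbolic measure in the coordinates $(u,e^{-s})$. Let $\Lambda$ be an independently scattered infinitely divisible noise on $\H$, with Gaussian variance $\sigma^2$ and L\'evy measure $\nu$, so that
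\[
\E e^{\beta\Lambda(A)}=e^{m(A)\psi(\beta)},\qquad
\psi(\beta)=\beta_0\beta+\frac{\sigma^2\beta^2}2+\int(e^{\beta z}-1-\beta z\one_{|z|\le1})\,\nu(dz).
\]
We always assume that $\Lambda$ is not deterministic, that $\int_{z>1}e^z\nu(dz)<\infty$, and that the drift $\beta_0$ is chosen to make $\psi(1)=0$. Fix a bounded open convex set $\mathsf B\subset\R^d$ of unit volume, and put
\[
A_t(x):=\{(u,s):s\le t,\ u\in x+e^{-s}\mathsf B\},\qquad X_t(x):=\Lambda(A_t(x)),\qquad W_t:=e^{X_t}.
\]
The measures $W_t(x)\,dx$ form a martingale. The threshold for the non-degeneracy of its limit is
\begin{equation}\label{eq:crit}
\psi'(1)=d,
\end{equation}
where the derivative is taken from the left; see \cite{BMa,BMu,RSV}, and \cite{BJ} for the sharp statement when $d=1$. In the \emph{critical} case \eqref{eq:crit} the limit vanishes. The problem is then to find a normalization that gives a non-trivial limit, and to decide whether this limit depends on the approximation of the field.

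For Gaussian noise the normalization is $\sqrt t$, by the work of Duplantier, Rhodes, Sheffield and Vargas \cite{D1,D2}. Uniqueness was obtained by Junnila and Saksman \cite{JS}; see also Powell \cite{Po} and Lacoin \cite{La}. For branching random walks the corresponding theorem is due to A\"id\'ekon and Shi \cite{AS}, with extensions to stable domains of attraction in \cite{HLZ,BM2}. Critical measures have also been built for Brownian local times \cite{Je}, for random multiplicative functions \cite{GW} and for non-Gaussian holomorphic chaos \cite{Guo}. As is observed in \cite{HKK}, few constructions exist for fields that are not asymptotically Gaussian. Our fields have the same non-Gaussian increment on every scale and no tree structure. To our knowledge, the critical problem has remained open for every noise with jumps, including the log-Poisson one. We solve it here for all noises satisfying \eqref{eq:crit}.

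Our approach to uniqueness is based on the idea of \cite{JS}. There one adds to a Gaussian field an independent field of very short range, large enough to make Kahane's convexity inequality applicable, and then uses non-atomicity to see that the addition has no effect in the limit. With jumps, covariances do not determine the law and may be infinite. We replace them by a Hellinger-type energy, and build the auxiliary field from the same L\'evy noise.

The comparison theorem concerns the following situation. Let $I:=[0,1]^d$ and $K\ge1$. Let $f_n,\wt f_n\colon I\times\H\to[0,1]$ be measurable kernels that vanish for $|x-u|>Ke^{-s}$, and also for $s$ beyond some level depending on $n$. Given finite measures $\rho_n$ on $I$, set
\[
d\mu_n(x):=\frac{e^{\Lambda(f_n(x))}}{\E e^{\Lambda(f_n(x))}}\,d\rho_n(x),\qquad \Lambda(f_n(x)):=\int_\H f_n(x;u,s)\,d\Lambda(u,s),
\]
and define $\wt\mu_n$ in the same way from $\wt f_n$. Condition \eqref{eq:crit} is not needed here.

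\begin{theorem}\label{thm:uniq}
Assume that for all $x$ and $s$
\begin{equation}\label{eq:eta}
e^{sd}\,\big|\{u:f_n(x;u,s)\ne\wt f_n(x;u,s)\}\big|\le\eta_n(s),
\end{equation}
where
\begin{equation}\label{eq:cond}
\int_0^\infty\!\sqrt{\eta_n(s)}\,ds\le K\quad\text{and}\quad\lim_{n\to\infty}\int_0^{s_0}\!\sqrt{\eta_n(s)}\,ds=0\ \text{ for every }s_0<\infty.
\end{equation}
Assume also that $\wt\mu_n$ converges in distribution to an almost surely non-atomic measure, and that $\sup_n\E\wt\mu_n(I)^p<\infty$ for some $p>1/2$. Then $\mu_n(g)-\wt\mu_n(g)\to0$ in probability for every $g\in C(I)$.
\end{theorem}

The proof occupies Section~\ref{sec:uniq}, after the preliminaries of Section~\ref{sec:not}. Sections~\ref{sec:aux} and~\ref{sec:crit} deal with the critical case. Let $(S_n)$ be the random walk started at $0$ whose step $\xi$ satisfies $\E e^{\theta\xi}=e^{\theta d+\psi(1-\theta)}$ for $0\le\theta\le1$. Condition \eqref{eq:crit} says that $\E\xi=0$. The normalization will be
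\[
a_n:=1/p_n,\qquad p_n:=\P(S_1\ge0,\dots,S_n\ge0).
\]
Let $\phi\ge0$ be a bounded and compactly supported function with integral one, and write $\phi_\varepsilon:=\varepsilon^{-d}\phi(\cdot/\varepsilon)$. We consider three approximations of the field.
\begin{enumerate}
\item[1.] $X_{1,t}:=X_t$.
\item[2.] $X_{2,t}:=\phi_{e^{-t}}*X_t$.
\item[3.] $X_{3,t}:=\lim_{t'\to\infty}\phi_{e^{-t}}*(X_{t'}-\E X_{t'})$, the convolution of the full field. To give it a meaning we assume, for this approximation only, that $\int_{z<-1}|z|^q\nu(dz)<\infty$ for some $q\in(1,2]$.
\end{enumerate}
The following is our main result.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:crit}. There is a random Radon measure $\mu$ on $\R^d$, almost surely non-atomic and of full support, with the following properties.
\begin{enumerate}
\item[(i)] For $j=1,2,3$ and every $g\in C_c(\R^d)$,
\[
a_{\lfloor t\rfloor}\int g(x)\frac{e^{X_{j,t}(x)}}{\E e^{X_{j,t}(x)}}\,dx\longrightarrow\mu(g)\quad\text{in probability as }t\to\infty.
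\]
\item[(ii)] For every $t>0$ the star equation $\mu=e^{X_t}\mu^t$ holds, where $\mu^t$ is independent of $X_t$ and has the law of $e^{-td}\mu(e^t\,\cdot)$.
\item[(iii)] If $\psi''(1)<\infty$, there is $c_*\in(0,\infty)$ such that $a_n\sim c_*^{-1}\sqrt{\pi\psi''(1)n/2}$, and for every $g\in C_c(\R^d)$ the derivative martingale $\int g\,(nd-X_n)e^{X_n}dx$ converges almost surely to $c_*\mu(g)$.
\end{enumerate}
\end{theorem}

The square root is not universal. Suppose that $y\mapsto\int_y^\infty e^z\nu(dz)$ is regularly varying of index $-\alpha$, with $1<\alpha<2$. Then $S_n$ is attracted to a spectrally negative stable law, so $\P(S_n\ge0)\to1/\alpha$, and $a_n$ is regularly varying of index $1-1/\alpha$ by \cite[Section 8.9]{BGT}. Thus every exponent in $(0,1/2]$ occurs. The theorem itself requires no regular variation.

\section{Notation and basic definitions}\label{sec:not}

We write $M(g)=\int g\,dM$, and $|M|$ for the total mass of a measure $M$. The letters $c$ and $C$ denote positive constants that may change from line to line.

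A noise with exponent $\psi$ can be defined on any $\sigma$-finite space $(E,m)$. A \emph{kernel} on a measurable space $T$ is a measurable function $f\colon T\times E\to[0,1]$ that vanishes outside $T\times E_0$ for some $E_0$ of finite measure. The integrals $\Lambda(f(x))$ are then well defined \cite{RR}, and we put
\[
W^f(x):=e^{\Lambda(f(x))}/\E e^{\Lambda(f(x))}.
\]
We always use real-valued, jointly measurable modifications of our fields. No regularity of the realizations is needed.

Let $\Phi(y):=y^2/(1+y)$. This function is convex on $[0,\infty)$, and $\frac12y\min(1,y)\le\Phi(y)\le y\min(1,y)$.

\begin{lemma}\label{lem:lln}
Let $Y_1,\dots,Y_l\ge0$ be integrable variables that can be divided into $N$ classes, each consisting of independent variables. With $\Theta:=\sum_i\E\Phi(Y_i)$ we have
\[
\E\Big|\sum_i(Y_i-\E Y_i)\Big|\le4\Theta+\sqrt{2N\Theta}.
\]
\end{lemma}

\begin{proof}
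The sum $\sum_iY_i\one_{Y_i>1}$ has mean at most $2\Theta$, and $\sum_iY_i\one_{Y_i\le1}$ has variance at most $2N\Theta$.
\end{proof}

We shall often use the following special case. Let $V\ge0$ be a field whose values all have the law of a variable $V_0$ of mean one. Suppose that space is cut into cells, divided into $N$ classes, and that the restrictions of $V$ to the cells of one class are independent. If a probability measure $P$ gives mass at most $r$ to each cell, Jensen's inequality gives $\Theta\le\E[V_0\min(1,rV_0)]$ for the integrals of $V$ over the cells. Hence
\begin{equation}\label{eq:lln}
\E|P(V)-1|\le\omega(r),
\end{equation}
where $\omega\le2$ is non-decreasing, $\omega(0+)=0$, and $\omega$ depends only on $N$ and the law of $V_0$.

We now define the quantity that replaces the covariance. For a probability measure $P$ on $T$, a function $k\colon T\to[0,1]$ and a kernel $f$, set
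\begin{gather*}
\En(P,k):=\frac{\sigma^2}8P(k)^2+\frac12\int\Big(\sqrt{P(e^{zk})}-1\Big)^2\nu(dz),\\
\En_f(P):=\int_E\En(P,f(\cdot,w))\,m(dw).
\end{gather*}
If $k$ is the indicator of a set of $P$-measure $t$, then $\En(P,k)$ equals
\[
G(t):=\frac{\sigma^2t^2}8+\frac12\int\Big(\sqrt{1+(e^z-1)t}-1\Big)^2\nu(dz).
\]
In general $\En(P,k)\le G(1)<\infty$. The function $G$ is convex, vanishes at $0$ and is positive on $(0,1]$. In particular $G(t)/t$ is non-decreasing. From $|\sqrt{1+vt}-1|=|v|t/(1+\sqrt{1+vt})$ we also get
\begin{equation}\label{eq:doub}
G(t)\le4N^2G(t')\qquad\text{for }t'\le t\le\min(1,Nt').
\end{equation}

Our convexity inequality is proved by Kahane's method of interpolation. For interpolation between infinitely divisible laws in general, see \cite{HPS}.

\begin{lemma}\label{lem:kahane}
Let $f,f'$ be kernels and $\gamma\ge0$. If $\En_f(P)+\gamma\ge\En_{f'}(P)$ for all probability measures $P$ on $T$, then for every finite measure $\rho$
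\[
\E\sqrt{\rho(W^f)}\le e^\gamma\,\E\sqrt{\rho(W^{f'})}.
\]
\end{lemma}

\begin{proof}
Assume first that $T$ is finite and $\rho\neq0$. Let $V_\theta$ be the field $W^f$ for a noise with control measure $\theta m$, realized so that the noise has independent increments in $\theta$. Define $V'_{\theta'}$ in the same way from $f'$ and an independent noise. Put $Z:=\rho(V_\theta V'_{\theta'})$ and $P:=Z^{-1}V_\theta V'_{\theta'}\rho$.

In the variable $\theta$, the process $Z$ is a positive martingale. Its continuous quadratic variation grows at the rate $\sigma^2Z^2\int P(f(\cdot,w))^2m(dw)$, and it jumps from $Z$ to $ZP(e^{zf(\cdot,w)})$ with intensity $m(dw)\nu(dz)$. Since
\[
\sqrt A-1-\tfrac12(A-1)=-\tfrac12(\sqrt A-1)^2,
\]
It\^o's formula shows that $\sqrt Z$ has drift $-\sqrt Z\,\En_f(P)$. The energy is bounded, and $\sup_\theta\sqrt Z$ is integrable by Doob's weak type inequality. Thus $F(\theta,\theta'):=\E\sqrt Z$ satisfies
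\[
\partial_\theta F=-\E[\sqrt Z\,\En_f(P)],\qquad\partial_{\theta'}F=-\E[\sqrt Z\,\En_{f'}(P)].
\]
Both derivatives are continuous, by stochastic continuity and uniform integrability. Therefore $\frac d{d\theta}F(\theta,1-\theta)\le\gamma F(\theta,1-\theta)$, which gives the claim.

For general $T$, replace $\rho$ by $|\rho|$ times the empirical measure of $l$ independent samples from $\rho/|\rho|$. By the law of large numbers, both total masses converge in $L^1$ as $l\to\infty$.
\end{proof}

\section{Comparison and uniqueness: Proof of Theorem~\ref{thm:uniq}}\label{sec:uniq}

The plan is as follows. We attach independent copies of the noise to the cells of a fine grid. The energy of this auxiliary field dominates the difference between the energies of our two kernels, so Lemma~\ref{lem:kahane} applies in both directions. The auxiliary field hardly changes a diffuse measure, while it lowers the expected square root of the mass of a concentrated one. Three copies of it then show that $\mu_n$ is diffuse, and that $\E\sqrt{\mu_n(g)}$ has the right asymptotics. Strict concavity converts this into convergence in probability.

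For the last step we work on two copies of the cube, $T:=I\times\{1,2\}$. Distances refer to the first coordinate. Partition $I$ into $L^d$ cubes $Q$ of side $1/L$, and identify $Q$ with $Q\times\{1,2\}$. Put $s_L:=\log(3KL)$.

\begin{lemma}\label{lem:dom}
Let $f,\wt f$ be kernels on $T$ that vanish for $|x-u|>Ke^{-s}$ and satisfy \eqref{eq:eta} with a function $\eta$ such that $\int_0^\infty\sqrt\eta\le K$. There is $\kappa>0$, depending only on $d$, $K$ and the noise, such that for all $L$ and $P$
\[
|\En_f(P)-\En_{\wt f}(P)|\le\kappa\sum_QG(P(Q))+\kappa\int_0^{s_L}\sqrt{\eta(s)}\,ds.
\]
\end{lemma}

\begin{proof}
Fix $w=(u,s)$ and write $k=f(\cdot,w)$, $\wt k=\wt f(\cdot,w)$. Put
\[
a:=P(\{x:|x-u|\le Ke^{-s}\}),\qquad b:=P(k\ne\wt k)\le a.
\]
We claim that, with $0/0=0$,
\begin{equation}\label{eq:point}
|\En(P,k)-\En(P,\wt k)|\le3b\,G(a)/a+C\sqrt b\,\one_{a>1/2}.
\end{equation}
For the Gaussian part, $|P(k)^2-P(\wt k)^2|\le2ab$. For a jump $z$, let $y:=\sqrt{1+(e^z-1)a}$. The numbers $A:=P(e^{zk})$ and $\wt A:=P(e^{z\wt k})$ lie between $1$ and $y^2$, and
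\[
|A-\wt A|\le|e^z-1|\,b=|y^2-1|\,b/a.
\]
On this interval the derivative of $J(A):=(\sqrt A-1)^2$ is at most $|y-1|/y$ in modulus. Hence
\[
|J(A)-J(\wt A)|\le(1+1/y)(y-1)^2\,b/a.
\]
We have $1+1/y\le3$ unless both $a>1/2$ and $z<-\log2$. In that case $A,\wt A\le1$, so $|J(A)-J(\wt A)|\le2|\sqrt A-\sqrt{\wt A}|\le2\sqrt b$. Since $\nu((-\infty,-\log2))<\infty$, this proves \eqref{eq:point}.

We integrate \eqref{eq:point} against $e^{sd}du$. By Fubini's theorem, $\int a\,e^{sd}du\le C$ and $\int b\,e^{sd}du\le\eta(s)$. We may assume that $\eta\le C$, so that $\eta\le C\sqrt\eta$. The first term of \eqref{eq:point} contributes at most $3G(1)\eta(s)$. By the Cauchy--Schwarz inequality and $\one_{a>1/2}\le2a$, the second contributes at most $C\sqrt{\eta(s)}$. This takes care of the range $s\le s_L$.

Let $s>s_L$, and let $Q^*$ be the union of the at most $3^d$ cubes that touch $Q$. If $x\in Q$ and $k(x)\ne\wt k(x)$, then $a\le P(Q^*)$. So the first term contributes at most
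\[
3\eta(s)\sum_QP(Q)\frac{G(P(Q^*))}{P(Q^*)}\le C\eta(s)\sum_QG(P(Q)),
\]
by \eqref{eq:doub}. The second term vanishes unless some $Q^*$ has mass above $1/2$, in which case $\sum_QG(P(Q))\ge G(3^{-d}/2)>0$. Its contribution is therefore at most $C\sqrt{\eta(s)}\sum_QG(P(Q))$. It remains to integrate in $s$.
\end{proof}

We now define the auxiliary field. Let $Y(x):=\zeta_Q$ for $x\in Q$, where the $\zeta_Q$ are independent copies of $\Lambda(A)$ with $m(A)=\kappa$. Then $e^Y$ is the field of an indicator kernel whose energy is $\kappa\sum_QG(P(Q))$. Let $Y_1,Y_2,Y_3$ be copies of $Y$, independent of each other and of everything else. For a finite measure $M$ on $T$ put
\[
F_i(M):=\E_Y\sqrt{M(e^{Y_1+\dots+Y_i})},\qquad F_0(M):=\sqrt{|M|},\qquad\delta_L(M):=\max_Q\frac{M(Q)}{|M|}.
\]

\begin{lemma}\label{lem:aux}
The following hold, with $c$, $c(r)$ and $\omega$ independent of $L$ and $M$.
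\begin{enumerate}
\item[(i)] $F_0\ge F_1\ge F_2\ge F_3$ and $F_1\ge cF_0$.
\item[(ii)] $F_0(M)-F_3(M)\le\omega(\delta_L(M))F_0(M)$, with $\omega$ as in \eqref{eq:lln}.
\item[(iii)] If $\delta_L(M)\ge r>0$, then $F_1(M)-F_2(M)\ge c(r)F_0(M)$, where $c(r)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $|M|=1$. Part (i) is Jensen's inequality, with $c=\E e^{\zeta/2}$, where $\zeta$ has the law of $\zeta_Q$. Part (ii) follows from \eqref{eq:lln} and $1-\sqrt y\le|y-1|$.

For (iii), choose $Q$ with $M(Q)\ge r$. Write $Z:=M(e^{Y_1})$ and $t:=M(e^{Y_1}\one_Q)/Z$. Averaging $e^{Y_2}$ outside $Q$ can only increase $F_2$. Hence
\[
F_1-F_2\ge\E[\sqrt Z\,\Gamma(t)],\qquad\Gamma(t):=1-\E\sqrt{1+(e^\zeta-1)t}.
\]
The function $\Gamma$ is convex, vanishes at $0$ and is positive on $(0,1]$, so it is increasing. Choose $\varepsilon>0$ with $\P(e^\zeta<\varepsilon)\le1/4$. With probability at least $1/2$ we have both $e^{Y_1}\ge\varepsilon$ on $Q$ and $Z\le4$. Then $Z\ge\varepsilon r$ and $t\ge\varepsilon r/4$, and (iii) follows.
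\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniq}]
We may assume that $0\le g\le1$. Give each copy of $I$ in $T$ the reference measure $\frac12g\rho_n$. Let $\wt M_n$ be the chaos measure obtained by using $\wt f_n$ on both copies. Let $M_n$ be obtained by using $f_n$ on the first copy, and either $f_n$ or $\wt f_n$ on the second. We shall prove, for both choices, that
\begin{equation}\label{eq:goal}
\E F_0(M_n)-\E F_0(\wt M_n)\to0.
\end{equation}

Put $\gamma_n:=\kappa\int_0^{s_L}\sqrt{\eta_n}$, which tends to $0$ for fixed $L$. Energies add when independent fields are added. Lemma~\ref{lem:dom} therefore allows us to apply Lemma~\ref{lem:kahane} to either field together with one copy of $Y$, against the other field. Further copies of $Y$ can be absorbed into the reference measure by conditioning. This gives
\begin{equation}\label{eq:chain}
e^{-\gamma_n}\E F_3(\wt M_n)\le\E F_2(M_n)\le\E F_1(M_n)\le e^{\gamma_n}\E F_0(\wt M_n).
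\end{equation}
In particular $\E F_0(M_n)$ is bounded, by Lemma~\ref{lem:aux}(i).

Call a quantity \emph{negligible} if $\lim_{L\to\infty}\limsup_{n\to\infty}$ of its modulus is zero. The variables $\sqrt{\wt\mu_n(I)}$ are uniformly integrable, and the limit of $\wt\mu_n$ has no atoms. The portmanteau theorem, applied to the closed cubes, shows that $\E\sqrt{\max_Q\wt\mu_n(Q)}$ is negligible. By Lemma~\ref{lem:aux}(ii), for every $r>0$,
\[
\E[F_0(\wt M_n)-F_3(\wt M_n)]\le\omega(r)\E F_0(\wt M_n)+2r^{-1/2}\E\sqrt{\max\nolimits_Q\wt\mu_n(Q)},
\]
so the left side is negligible. Thus all four terms of \eqref{eq:chain} differ negligibly from $\E F_0(\wt M_n)$.

In particular $\E[F_1(M_n)-F_2(M_n)]$ is negligible. By Lemma~\ref{lem:aux}(iii), so is $\E[F_0(M_n);\delta_L(M_n)\ge r]$ for each $r>0$. Lemma~\ref{lem:aux}(ii) now shows that $\E[F_0(M_n)-F_1(M_n)]$ is negligible. The expression in \eqref{eq:goal} is therefore negligible, and it does not depend on $L$. This proves \eqref{eq:goal}.

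Finally, write $U_n:=\sqrt{\mu_n(g)}$ and $V_n:=\sqrt{\wt\mu_n(g)}$. The two cases of \eqref{eq:goal} give
\[
\E\frac{(U_n-V_n)^2}{8(U_n+V_n)}\le\E\bigg[\sqrt{\frac{U_n^2+V_n^2}2}-\frac{U_n+V_n}2\bigg]\to0.
\]
Since $\E(U_n+V_n)$ is bounded, the Cauchy--Schwarz inequality gives $\E|U_n-V_n|\to0$. Hence $U_n^2-V_n^2\to0$ in probability.
\end{proof}

\section{Three auxiliary results}\label{sec:aux}

From now on we assume \eqref{eq:crit}. The step $\xi$ is non-degenerate and satisfies $\E\xi=0$ and $\E e^\xi<\infty$. Its left tail may be heavy. Call $j\ge0$ a \emph{ladder epoch} if $S_j<S_i$ for all $i<j$. For $r\ge0$ put
\begin{gather*}
p_n(r):=\P\big(\min_{i\le n}S_i\ge-r\big),\qquad b_j(r):=\P(j\text{ is a ladder epoch},\ S_j\ge-r),\\
h(r):=\sum_{j\ge0}b_j(r).
\end{gather*}
For $r<0$ set $p_n(r)=h(r)=0$. The renewal function $h$ satisfies $h(0)=1$ and $h(r)\le C(1+r)$, and $p_n\to0$ because the walk oscillates. Estimates like the following are standard under regular variation. We prove them because we do not assume it.

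\begin{lemma}\label{lem:walk}
For $r,y\ge0$ and $1\le k\le n$ the following hold.
\begin{enumerate}
\item[(i)] $\P(\min_{i\le n}S_i\ge-r,\ r+S_n\le y)\le C(1+r)(1+y)^2n^{-3/2}$. In particular $b_n(r)\le C(1+r)^3n^{-3/2}$.
\item[(ii)] $p_n\ge c/n$, $\ p_{\lfloor n/2\rfloor}\le Cp_n$, $\ p_n(r)\le C(1+r)p_n$, and
\begin{equation}\label{eq:star}
\sum_{j=k}^nj^{-5/4}p_{n-j}\le Ck^{-1/4}p_n.
\end{equation}
\item[(iii)] $p_{n+1}/p_n\to1$, $\ p_n(r)/p_n\to h(r)$, and $h(r)=\E h(r+\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q_n:=\P(S_1<0,\dots,S_n<0)$ and $p_0=q_0=1$. We use the Sparre Andersen identities \cite[Chapter XII]{F}
\begin{equation}\label{eq:SA}
\sum_{j=0}^nq_jp_{n-j}=1,\qquad np_n=\sum_{j=1}^n\P(S_j\ge0)\,p_{n-j}.
\end{equation}
Put $\bar p_n:=n^{-1}\sum_{j<n}p_j$, and define $\bar q_n$ similarly. The first identity gives $\bar p_n\bar q_n\le2/n$.

The first passage time below $-r$ is a sum $\tau_1+\dots+\tau_N$ of independent ladder intervals, where $N$ is a stopping time with $\E N=h(r)$, and $\E\min(\tau_1,n)=n\bar p_n$. If this sum exceeds $n$, then $\sum_{i\le N}\min(\tau_i,n)\ge n$. Wald's identity and Markov's inequality give the first bound below. The second follows in the same way from the weak ascending ladder epochs:
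\begin{equation}\label{eq:wald}
p_n(r)\le C(1+r)\bar p_n,\qquad\P\big(\max_{i\le n}S_i\le y\big)\le C(1+y)\bar q_n.
\end{equation}

(i) Let $n\ge3$ and $l=\lfloor n/3\rfloor$. On the event in question, the first $l$ steps keep the walk at or above $-r$. The last $l$ steps, read backwards, form a walk that stays at or below $y$. Given these two blocks, the sum of the remaining steps must lie in an interval of length $y$. This has probability at most $C(1+y)l^{-1/2}$ by the Kolmogorov--Rogozin inequality \cite[Chapter III]{Pe}. Now use \eqref{eq:wald} and $\bar p_l\bar q_l\le2/l$. The bound on $b_n(r)$ is the case $y=r$.

(ii) We first show that $\inf_n\P(S_n\ge0)>0$. Let $\chi(\theta):=\E(e^{\theta\xi}-1-\theta\xi)$, so that $\chi(\theta)\ge c\theta^2$ on $[0,1]$. For $v\le0$ we have $e^{2v}-1-2v\le4(e^v-1-v)$. Since $\E e^\xi<\infty$, it follows that
\[
\chi(2\theta)\le4\chi(\theta)+C\theta^2\le C\chi(\theta)\qquad\text{for }0\le\theta\le1/4.
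\]
For large $n$ choose such a $\theta$ with $\chi(\theta)=1/n$. Then $\E e^{\theta S_n}\ge2$ and $\E e^{2\theta S_n}\le C$, so $\P(S_n>0)\ge c$ by the Cauchy--Schwarz inequality. For the remaining $n$ we use $\E S_n=0$.

The second identity in \eqref{eq:SA} now gives $\sum_{j\le n}p_j\le Cnp_n$. Together with \eqref{eq:wald} and the monotonicity of $p_n$, this yields the first three claims. For \eqref{eq:star}, use $p_{n-j}\le Cp_n$ when $j\le n/2$. The other terms add up to at most $Cn^{-5/4}\cdot np_n$.

(iii) By (i), $p_n-p_{n+1}\le C(1+y)^2n^{-3/2}+p_n\P(\xi<-y)$ for every $y$. Since $p_n\ge c/n$, we get $p_{n+1}/p_n\to1$. Splitting the path at its first minimum gives
\[
p_n(r)=\sum_{j\le n}b_j(r)p_{n-j},
\]
so $p_n(r)/p_n\to h(r)$ by (i) and \eqref{eq:star}. The last claim follows from $p_{n+1}(r)=\E p_n(r+\xi)$ by dominated convergence.
\end{proof}

We return to the field. Let $\F_t$ be generated by the noise on $\{s\le t\}$, and fix $r_0$ with $\mathsf B\subset B(0,r_0)$. Define $\P^x$ on $\F_n$ by the density $W_n(x)$. Under $\P^x$ the noise is still independently scattered. It is exponentially tilted on $A_n(x)$ and unchanged elsewhere, and
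\[
S_n(x):=nd-X_n(x)
\]
has the law of the walk $S_n$. As in the theory of branching random walks \cite{BK,AS}, we introduce a barrier:
\[
\B_n(x):=\{S_i(x)\ge0\text{ for all }i\le n\},\qquad\lambda_n(dx):=a_nW_n(x)\one_{\B_n(x)}\,dx.
\]
The mean of $\lambda_n$ is the Lebesgue measure. The next lemma is a truncated second moment estimate in the spirit of \cite{BM1}.

\begin{lemma}\label{lem:local}
If $1\le k\le n$ and $Q$ is a cube of diameter at most $r_0e^{-k}$, then
\[
\E\Phi(\lambda_n(Q))\le C|Q|k^{-1/4}.
\]
\end{lemma}

\begin{proof}
It suffices to prove that for $x\in Q$
\begin{equation}\label{eq:loc}
\E^x\big[\one_{\B_n(x)}\min(1,\lambda_n(Q))\big]\le Ck^{-1/4}p_n.
\end{equation}
The cube is covered by the sets
\[
R_j:=\{y:2r_0e^{-j}\le|y-x|<2r_0e^{1-j}\}\quad(k\le j<n),\qquad R_n:=B(x,2r_0e^{1-n}).
\]
Fix $y\in R_j$. The set $A_n(y)\setminus A_j(y)$ is disjoint from $A_n(x)$. Write $S_j=S_j(x)$ and
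\[
U(y):=-\Lambda(A_j(x)\setminus A_j(y)),\qquad V(y):=\Lambda(A_j(y)\setminus A_j(x)),
\]
so that $S_j(y)=S_j-U-V$. Let $\mathcal G$ be generated by the noise on $A_n(x)$. Under $\P^x$ the variable $V$ is independent of $\mathcal G$, and $\E^xe^V=\E^xe^U=1$. We integrate out the scales beyond $j$, and then use Lemma~\ref{lem:walk}(ii) and $e^vv_-\le1$. On $\B_n(x)$ this gives
\begin{align*}
\E^x[W_n(y)\one_{\B_n(y)}\mid\mathcal G]&\le\E^x[W_j(y)\,p_{n-j}(S_j(y))\mid\mathcal G]\\
&\le Cp_{n-j}e^{jd-S_j}\,\E^x[e^{U+V}(1+S_j+U_-+V_-)\mid\mathcal G]\\
&\le Cp_{n-j}e^{jd-S_j/2}(1+e^U).
\end{align*}
Let $\Xi_j$ be the average of $1+e^{U(y)}$ over $R_j$. It depends only on the noise on $A_j(x)$, and $\E^x\Xi_j=2$. We have $|R_j|\le Ce^{-jd}$. Also $a_np_{n-j}\le Cj$ by Lemma~\ref{lem:walk}(ii), as one sees by treating $j\le n/2$ and $j>n/2$ separately. Hence
\[
\E^x[\lambda_n(R_j)\mid\mathcal G]\le Cje^{-S_j/2}\Xi_j\qquad\text{on }\B_n(x).
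\]
The function $\min(1,\cdot)$ is concave and subadditive. By this and the Markov property at time $j$, the left side of \eqref{eq:loc} is at most
\[
C\sum_{j=k}^np_{n-j}\,\E^x\big[\one_{\B_j(x)}(1+S_j)\min(1,je^{-S_j/2}\Xi_j)\big].
\]
By Lemma~\ref{lem:walk}(i), the event $S_j\le16\log(j+1)$ contributes at most $Cj^{-3/2}\log^3(j+1)$ to the expectation. On its complement $(1+S_j)e^{-S_j/2}\le Cj^{-4}$, so the contribution is at most $Cj^{-3}$. Now \eqref{eq:star} gives \eqref{eq:loc}.
\end{proof}

To remove a barrier one usually bounds the supremum of the field. We avoid this by splitting each path at its minimum, and using the fact that a deep minimum makes the total mass large. Put
\[
\ell_j(x):=W_j(x)\one\{S_j(x)<S_i(x)\text{ for all }i<j\}.
\]
Fix a compact set $J$, let $J'$ be its $1$-neighbourhood, and for $R\ge e+|J'|$ define
\[
\Omega_j:=\Big\{\int_{J'}W_j(y)\,dy\le R\Big\},\qquad\Omega_*:=\bigcap_{j\ge0}\Omega_j.
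\]
Doob's inequality gives $\P(\Omega_*^c)\le|J'|/R$.

\begin{lemma}\label{lem:ladder}
For $x\in J$ and $j\ge1$ we have $\E[\ell_j(x)\one_{\Omega_j}]\le C(\log R)^3j^{-5/4}$. If $\psi''(1)<\infty$, then also $\E[\ell_j(x)|S_j(x)|\one_{\Omega_j}]\le C(\log R)^4j^{-5/4}$.
\end{lemma}

\begin{proof}
Let $\Delta:=B(x,j^{-4}e^{-j})$. Since $\mathsf B$ is convex, for $y\in\Delta$
\[
m(A_j(x)\triangle A_j(y))\le C\int_0^je^s|x-y|\,ds\le Cj^{-4}.
\]
For both the original and the tilted noise, the probability of $|\Lambda(A)|>1/2$ is at most $Cm(A)$. To see this, separate the jumps of modulus above $1$ and apply Chebyshev's inequality to the rest. Therefore $\P^x(|X_j(y)-X_j(x)|>1)\le Cj^{-4}$.

By Markov's inequality, outside an event $\mathcal N$ with $\P^x(\mathcal N)\le Cj^{-4}$ we have $X_j(y)\ge X_j(x)-1$ on at least half of $\Delta$. In that case $\int_{J'}W_j\ge cj^{-4d}e^{-S_j(x)}$. So on $\Omega_j\setminus\mathcal N$ we have $S_j(x)\ge-r_j$, where $r_j:=C\log(Rj)$. The two expectations are thus at most
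\[
b_j(r_j)+\P^x(\mathcal N)\qquad\text{and}\qquad r_jb_j(r_j)+\big(j\psi''(1)\P^x(\mathcal N)\big)^{1/2},
\]
respectively, and Lemma~\ref{lem:walk}(i) applies.
\end{proof}

\section{The critical chaos (Proof of Theorem~\ref{thm:main})}\label{sec:crit}

The proof proceeds in four steps.
\begin{enumerate}
\item Proposition~\ref{prop:barrier} shows that the measures $\lambda_n$ converge.
\item Proposition~\ref{prop:exist} constructs $\mu$ by summing rescaled copies of their limit over the time of the minimum.
\item Theorem~\ref{thm:uniq} transfers the convergence to the other approximations.
\item We deduce the star equation, the full support and the convergence of the derivative martingale.
\end{enumerate}
By Lemma~\ref{lem:walk}(iii), the measures $D_k(dx):=h(S_k(x))W_k(x)\one_{\B_k(x)}\,dx$ form a non-negative martingale. Let $\lambda$ be its almost sure vague limit.

\begin{proposition}\label{prop:barrier}
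The measure $\lambda$ is almost surely non-atomic, and its mean is the Lebesgue measure. For every $g\in L^1(\R^d)$, both $\lambda_n(g)$ and $D_n(g)$ converge to $\lambda(g)$ in $L^1(\P)$.
\end{proposition}

\begin{proof}
Let first $g\in C_c(\R^d)$ with $0\le g\le1$. By Lemma~\ref{lem:walk} and dominated convergence, as $n\to\infty$,
\[
\E[\lambda_n(g)\mid\F_k]=\int gW_k\one_{\B_k}\frac{p_{n-k}(S_k)}{p_n}\,dx\to D_k(g)\quad\text{in }L^1(\P).
\]
Take a grid of cubes $Q$ of diameter $r_0e^{-k}$. Given $\F_k$, the variable $\lambda_n(g\one_Q)$ depends only on the noise at points $(u,s)$ with $s>k$ and $u$ within distance $r_0e^{-k}$ of $Q$. These variables can thus be divided into a bounded number of conditionally independent classes. We apply Lemma~\ref{lem:lln} conditionally, take expectations and use Lemma~\ref{lem:local}. This gives
\[
\limsup_{n\to\infty}\E|\lambda_n(g)-D_k(g)|\le C_gk^{-1/8}.
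\]
Hence $\lambda_n(g)$ is a Cauchy sequence in $L^1(\P)$, and $D_k(g)$ converges in $L^1(\P)$ to the same limit, which must be $\lambda(g)$. So $\lambda$ has the same mean as $\lambda_n$ and $D_n$, and the convergence extends to $g\in L^1(\R^d)$ by density.

By Lemma~\ref{lem:local} and Fatou's lemma, the sum of $\E\Phi(\lambda(Q))$ over the cubes that meet a fixed compact set is $O(k^{-1/4})$. An atom of size $\alpha$ would contribute at least $\Phi(\alpha)$ to $\sum_Q\Phi(\lambda(Q))$ for every $k$. So there are no atoms.
\end{proof}

\begin{proposition}\label{prop:exist}
There is an almost surely non-atomic random Radon measure $\mu\ge\lambda$ such that $a_n\int gW_n\,dx\to\mu(g)$ in probability for every compactly supported $g\in L^1(\R^d)$. Moreover, $\sup_n\E|a_n\int gW_n\,dx|^p<\infty$ for $0<p<1$.
\end{proposition}

\begin{proof}
We may assume that $g\ge0$, with support in $J$. For $j\le n$ put
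\begin{gather*}
W_{j,n}(x):=\frac{W_n(x)}{W_j(x)}\one\{S_i(x)\ge S_j(x)\text{ for }j\le i\le n\},\\
\lambda^j_n(dx):=a_{n-j}W_{j,n}(x)\,dx.
\end{gather*}
The map $(u,s)\mapsto(e^ju,s-j)$ preserves $m$. Hence $\lambda_n^j$ is a rescaled copy of $\lambda_{n-j}$, is independent of $\F_j$, and has the Lebesgue measure as its mean. Let $\lambda^j$ be its limit. Proposition~\ref{prop:barrier}, applied conditionally on $\F_j$, gives $\lambda^j_n(g\ell_j)\to\lambda^j(g\ell_j)$ in $L^1(\P)$.

Splitting each path at its first minimum, we get $W_n=\sum_{j\le n}\ell_jW_{j,n}$. Therefore
\begin{equation}\label{eq:dec}
a_n\int gW_n\,dx=\sum_{j=0}^n\frac{p_{n-j}}{p_n}\lambda_n^j(g\ell_j).
\end{equation}
The $j$th term converges to $\lambda^j(g\ell_j)$. By Lemma~\ref{lem:ladder} and \eqref{eq:star}, for $1\le k\le n$,
\begin{equation}\label{eq:tail}
\E\Big[\one_{\Omega_*}\sum_{j=k}^n\frac{p_{n-j}}{p_n}\lambda_n^j(g\ell_j)\Big]\le C(\log R)^3k^{-1/4}\int g\,dx.
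\end{equation}
The same bound holds for $\sum_{j\ge k}\lambda^j(g\ell_j)$. Since $\P(\Omega_*)\to1$ as $R\to\infty$, the measure
\[
\mu:=\sum_{j\ge0}\ell_j\lambda^j
\]
is almost surely locally finite, and \eqref{eq:dec} converges to $\mu(g)$ in probability. Each summand is non-atomic, and the first one is $\lambda$.

Finally, \eqref{eq:tail} with $k=1$ and Markov's inequality give
\[
\P\Big(a_n\int gW_n\,dx>R\Big)\le C_g(\log R)^3/R,
\]
which proves the moment bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) It suffices to work on the unit cube, along an arbitrary sequence $t\to\infty$. We use the reference measures $a_{\lfloor t\rfloor}dx$. By Proposition~\ref{prop:exist}, the kernels $\one_{A_{\lfloor t\rfloor}(x)}$ may serve as $\wt f$ in Theorem~\ref{thm:uniq}. For $X_{1,t}$, conditions \eqref{eq:eta} and \eqref{eq:cond} hold with $\eta=\one_{[\lfloor t\rfloor,t]}$. This proves the first case.

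For $X_{2,t}$, write $\varepsilon=e^{-t}$ and
\[
k_t(x;u,s):=\int\phi_\varepsilon(x-y)\one\{u\in y+e^{-s}\mathsf B\}\,dy\in[0,1].
\]
By the stochastic Fubini theorem, $X_{2,t}$ has the kernel $k_t\one_{s\le t}$. This kernel vanishes for $|x-u|>Ce^{-s}$. It differs from $\one_{A_t(x)}$ only when $u$ is within distance $C\varepsilon$ of the boundary of $x+e^{-s}\mathsf B$. So we may take
\[
\eta(s)=Ce^{s-t}\one_{s\le t}+\one_{[\lfloor t\rfloor,t]}(s),
\]
and Theorem~\ref{thm:uniq} applies again.

For $X_{3,t}$ we must include the scales $s>t$. There $k_t\le Ce^{(t-s)d}$, and $k_t$ vanishes for $|x-u|>C\varepsilon$. Hence $\int k_t^q\,dm<\infty$, and the integral of $k_t\one_{s>t}$ against the centred noise converges in $L^q(\P)$. The Laplace exponent of the centred noise is at most $C\beta^q$ on $[0,1]$, so by Fatou's lemma the exponential of this integral has finite mean. Let $V_t(x)$ be this exponential, normalized to have mean one.

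The measure for $X_{3,t}$ is $V_tM_t$, where $M_t$ is the measure for $X_{2,t}$. The field $V_t$ is independent of $M_t$ and has range of dependence $C\varepsilon$. By scaling, the law of $V_t(x)$ depends on neither $x$ nor $t$. We apply \eqref{eq:lln} conditionally, with cubes $Q$ of side $\varepsilon$. For $0\le g\le1$ and $r>0$ this gives
\[
\E\big[|M_t(gV_t)-M_t(g)|\bigm|M_t\big]\le\omega(r)M_t(g)+2r^{-1}\max_QM_t(g\one_Q).
\]
The maximum tends to zero in probability, because $M_t$ converges to the non-atomic measure $\mu$. This completes the proof of (i).

(ii) The measures $a_n(W_{t+n}/W_t)\,dx$ are rescaled copies of $a_nW_n\,dx$ and are independent of $\F_t$. Let $\mu^t$ be their limit, which has the stated law. Proposition~\ref{prop:exist}, applied conditionally to $gW_t\in L^1$, gives $a_n\int gW_{t+n}\,dx\to\mu^t(gW_t)$. By (i) and $a_{n+1}/a_n\to1$, the limit is also $\mu(g)$. This is the star equation.

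Now let $O$ be a non-empty open set. As $W_t>0$, we have $\mu(O)>0$ whenever $\mu^t(O)>0$. The set $O$ contains a number of cubes of side $e^{-t}$, at mutual distances above $2r_0e^{-t}$, that tends to infinity with $t$. The measure $\mu^t$ charges them independently, each with probability $\P(\mu(I)>0)$, which is positive since $\mu\ge\lambda$. Hence $\mu(O)>0$ almost surely, and $\mu$ has full support.

(iii) The step $\xi$ has variance $\psi''(1)$. Let $c_*$ be the mean modulus of the first strict descending ladder height. Classical fluctuation theory \cite[Sections XII.7 and XVIII.5]{F} and the renewal theorem give
\[
0<c_*<\infty,\qquad p_n\sim c_*\sqrt{\frac2{\pi\psi''(1)n}},\qquad h(y)\sim y/c_*\quad(y\to\infty).
\]
For $g\ge0$ with support in $J$, set
\begin{align*}
N_n&:=\sum_{j\le n}\one_{\Omega_j}\int g\ell_jW_{j,n}\,h(S_n-S_j)\,dx,\\
N_n'&:=\sum_{j\le n}\one_{\Omega_j}\int g\ell_jW_{j,n}|S_j|\,dx.
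\end{align*}
The $j$th term of $N_n$ is a non-negative martingale in $n\ge j$. It converges in $L^1$ to $\one_{\Omega_j}\lambda^j(g\ell_j)$ by Proposition~\ref{prop:barrier}, and the means are summable in $j$ by Lemma~\ref{lem:ladder}. Thus $N_n$ is an $L^1$-bounded submartingale, and it converges almost surely to $\mu(g)$ on $\Omega_*$.

The $j$th term of $N'_n$ is a non-negative supermartingale, and the initial values have summable means by Lemma~\ref{lem:ladder}. After subtracting the initial values we obtain an $L^1$-bounded supermartingale, so $N'_n$ converges almost surely. The limit is zero, since $\E N_n'=O(p_n)$ by \eqref{eq:star}. Likewise the non-negative martingale $\int gW_n\,dx$ tends to zero almost surely, by Proposition~\ref{prop:exist} and $a_n\to\infty$.

For every $\delta>0$ we have $|y-c_*h(y)|\le\delta h(y)+C_\delta$ on $[0,\infty)$. Writing $S_n=(S_n-S_j)-|S_j|$ at the first minimum $j$, we find that on $\Omega_*$
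\[
\Big|\int gS_nW_n\,dx-c_*N_n\Big|\le\delta N_n+C_\delta\int gW_n\,dx+N_n'.
\]
We let $n\to\infty$, then $\delta\to0$ and finally $R\to\infty$.
\end{proof}

\begin{remark}
The exactly scale invariant field of \cite{BMu} on the line is $X_t$, with $\mathsf B=(-\frac12,\frac12)$, plus an independent field of the form $\Lambda(A(x))$ with $m(A(x))=1$. The exponential of the added field is locally integrable. Proposition~\ref{prop:exist}, applied conditionally, therefore also gives the critical chaos of that model.
\end{remark}

\begin{remark}
We have not treated the supercritical phase $\psi'(1)>d$. There one expects atomic limits, to which Theorem~\ref{thm:uniq} does not apply. Also, the existence proof uses that the pulses are indicator functions on all scales. It would be interesting to know which integrability conditions are needed for the more general pulses of \cite{RSV}.
\end{remark}

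\end{document}
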